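# Deterministic Logconcave Integration: Sparse Packing Bodies in Quasi-polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether randomness is needed to compute the volume of a convex body whose description is known. Sampling solves this problem in polynomial time for every convex body, but published deterministic approximation schemes cover only special or perturbative families of polytopes. Our main result is a deterministic algorithm that computes the volume of any $\Delta$-sparse packing body in $\mathbb R^n$ to relative error $\varepsilon$ in time $\exp(\mathrm{poly}(\Delta,\log(n/\varepsilon)))$. The local constraints may be arbitrary down-closed convex sets, accessed by zeroth-order queries. In particular, we obtain quasi-polynomial approximation schemes for the relaxed independence polytope and the fractional matching polytope of graphs of polylogarithmic degree, without the truncation required in earlier work.

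The main tool is a criterion under which Langevin dynamics can estimate an expectation using polylogarithmically many random bits. It relies on convexity and local analyticity, and needs no decay of correlations. It also yields a deterministic quasi-polynomial approximation scheme for dense Ising models under the spectral condition.

## 1 Introduction

We study the deterministic complexity of volume computation. Since the work of Dyer, Frieze, and Kannan [DFK91], volume has been a standard example of the power of randomness. With a membership oracle, a randomized algorithm needs polynomially many queries, while a deterministic one needs exponentially many [Ele86, BF87].

This lower bound says nothing about bodies with a known description, and it is a long-standing question whether the volume of an explicit polytope can be approximated efficiently without randomness. The question has remained open even for a polytope as simple as
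$$\{x\in[0,1]^V:\ x_u+x_v\le 1\ \text{ for every edge } uv\},\tag{1.1}$$
where the graph has bounded degree.

In this work, we give a deterministic quasi-polynomial algorithm for (1.1), and for every convex body cut out by sparse down-closed constraints. The algorithm runs a logconcave sampler on each of a small, explicit set of noise sequences and averages the results.

### 1.1 Background and results

#### 1.1.1 Volume of sparse packing bodies

**Randomized algorithms.** Randomized volume algorithms reduce the problem to sampling. Recent samplers are built on Gaussian smoothing: they add Gaussian noise to a point, and then sample the point again conditioned on its noisy version [LST21, KVZ24]. Kook and Vempala [KV25] used this approach to sample arbitrary logconcave distributions in Rényi divergence with zeroth-order queries. Cold-start sampling and rounding have since been improved further [KV26, LPST26].

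**Deterministic algorithms.** For general polytopes, published deterministic algorithms either take exponential time [Law91] or lose an exponential factor [BR21]. Approximation schemes are known in restricted settings.

- Gamarnik and Smedira [GS23] gave a quasi-polynomial scheme for (1.1) on graphs of maximum degree $\Delta$, with the variables truncated to $[0,\frac12+O(\Delta^{-2})]$.
- Bencs and Regts [BeR24] obtained polynomial time for the larger interval $[0,\frac12+O(\Delta^{-1})]$.
- Guo and N [GN24] obtained polynomial time for the fractional matching polytope truncated to $[0,\frac1\Delta+O(\Delta^{-2})]$.
- Gunluk [Gun26] treated the cube cut by a fixed number of constraints.

In the first three results, the truncation makes the polytope a small perturbation of a cube, so that correlation decay or a cluster expansion applies. Guo and N posed the untruncated problem as a challenge that appeared to be beyond existing deterministic methods.

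**Removing the truncation (§3).** For $S\subseteq[n]$, call $g:\mathbb R_+^S\to\mathbb R_+$ a *packing gauge* if it is convex, positively homogeneous, nondecreasing in each coordinate, and satisfies $g(x)\le\sum_{i\in S}x_i$. A *$\Delta$-sparse packing body* is a set
$$\mathcal K=\{x\in[0,1]^n:\ g_S(x_S)\le1\ \text{ for all }S\in\mathcal S\}.$$
Here each $g_S$ is a packing gauge, and $\mathcal S$ is a list of nonempty sets of size at most $\Delta$, with each $i\in[n]$ in at most $\Delta$ of them.

The cube and the upper bound on $g$ are only normalizations. Any convex body in $\mathbb R_+^n$ cut out by sparse down-closed convex constraints takes this form once each coordinate is divided by its maximum over the body. We assume access to oracles that evaluate the gauges to any requested precision.

**Theorem 1.1** (Deterministic volume computation). *There is a universal constant $C$ and a deterministic algorithm with the following guarantee. Given a $\Delta$-sparse packing body $\mathcal K\subset\mathbb R^n$ with $n,\Delta\ge2$, and $\varepsilon\in(0,1/2)$, it outputs $\widehat V$ with $|\widehat V-\mathrm{vol}\,\mathcal K|\le\varepsilon\,\mathrm{vol}\,\mathcal K$, using*
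$$\exp\big((\Delta\log(n/\varepsilon))^{C}\big)$$
*bit operations and oracle queries.*

The exponent is polynomial in $\Delta$, so the running time remains quasi-polynomial when $\Delta$ is polylogarithmic in $n$.

**Corollary 1.2.** *The following can be approximated deterministically to relative error $\varepsilon$ in time $\exp((\Delta\log(n/\varepsilon))^{O(1)})$ times a polynomial in the input size.*

1. *The volume of a polytope $\{x\in\mathbb R^n_+:Ax\le\mathbf 1\}$, where $A\ge0$ is rational with at most $\Delta$ nonzero entries in each row and column. This includes the untruncated relaxed independence and fractional matching polytopes of graphs of maximum degree $\Delta$.*
2. *The number of linear extensions of an $n$-element poset in which each element is comparable to at most $\Delta$ others.*

#### 1.1.2 Langevin dynamics with few random bits

**The difficulty.** Existing ways to derandomize Markov chains, such as [FGW+23, CFG+25], control the total influence of one variable on the others, which is an $\ell_1$ quantity. Convexity provides contraction only in $\ell_2$. Moreover, hard constraints make the trajectory of a sampler a nonsmooth function of its noise.

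**A criterion for derandomization (§2).** Theorem 2.2 shows that $\ell_2$ contraction suffices when the gradient of the potential is close to an analytic function near each point of a typical polytope. The noise is a normalized sum of polylogarithmically many independent blocks, each with limited independence. This generator, and its analysis by replacing one block at a time, are due to Kane [Kan11], who used them for polynomial threshold functions.

**(1) Proof sketch.** Fix all blocks but one. The derivatives of the Langevin trajectory with respect to the noise obey dimension-free bounds. Hence, when the remaining block is Gaussian, every iterate is very close to a polynomial of polylogarithmic degree in that block.

These polynomials nearly satisfy the Langevin recursion, and this can be certified by low-degree moments alone. They therefore still nearly satisfy it when the block has only limited independence. By contraction, an approximate solution of the recursion is close to the true one. Only one step of the recursion is certified at a time, so the degree does not compound along the trajectory.

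**(2) Application to volume.** The substitution $x_i=w_i^2$ makes the uniform distribution on a packing body strongly logconcave. Power substitutions of this kind appear in Klartag's work on unconditional measures [Kla13]. We then smooth by a Gaussian of inverse polylogarithmic variance.

The gradient of the smoothed potential is determined by the mean of the conditional distribution in the backward step of the proximal sampler [LST21, KV25]. At a typical point, the nearly tight constraints form small clusters, so this conditional distribution is almost a product of low-dimensional factors. Its mean is then locally almost analytic and can be computed by brute force. The cluster bound is the shattering argument of Beck and Alon [Bec91, Alo91]. We express it by linear inequalities, so that the algorithm can project onto the typical set without losing contraction.

#### 1.1.3 Dense interactions

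The criterion itself does not require sparsity. Bauerschmidt and Bodineau [BB19] and Eldan, Koehler, and Zeitouni [EKZ22] proved functional inequalities for Ising models under a spectral condition, which lead to efficient randomized algorithms. We obtain a deterministic algorithm under the same condition.

**Theorem 1.3.** *Let $J$ be a rational symmetric $n\times n$ matrix with $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\kappa$ for a given $\kappa\in(0,1)$, and let $b\in\mathbb Q^n$. Then $\sum_{s\in\{\pm1\}^n}\exp(\frac12s^{\mathsf T}Js+b\cdot s)$ can be approximated deterministically to relative error $\varepsilon$ (with the output given as a logarithm) in time $\exp((\kappa^{-1}\log(n/\varepsilon))^{O(1)})$ times a polynomial in the input size.*

#### 1.1.4 What remains open

We do not settle the question for general polytopes. Sparsity and down-closedness are both used to keep the clusters small. Our running time is also quasi-polynomial rather than polynomial, even for constant $\Delta$, and we have not optimized its exponent.

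### 1.2 Preliminaries

**Notation.** We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm of a tensor, and $\|\cdot\|_{L^p}$ for the $L^p$ norm of a random variable or of the length of a random vector.

For a smooth map $G$ into $\mathbb R^n$, set
$$\|D^jG\|=\sup_{|u|=1}\|D^j\langle u,G\rangle\|_{\rm HS}.$$
This is the operator norm of $D^jG$ as a linear map from the $j$-fold tensor power of the domain to $\mathbb R^n$.

**Standard facts.** We use the following.

- **(F1)** [BL76] If a probability measure has a density $e^{-V}$ with $V-\frac\alpha2|\cdot|^2$ convex, then $\mathrm{Var}\,\phi\le\alpha^{-1}\mathbb E|\nabla\phi|^2$ for all smooth $\phi$. We call such a measure $\alpha$-strongly logconcave.
- **(F2)** [Pis86] For a standard Gaussian input, a smooth map $G$ into a Euclidean space, and $p\ge2$, we have $\|G-\mathbb EG\|_{L^p}\le2\sqrt p\,\big\|\,\|DG\|_{\rm HS}\big\|_{L^p}$.
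- **(F3)** [Har60] Under a product measure on $\mathbb R^k$, an increasing event and a decreasing event are nonpositively correlated.
- **(F4)** [BCKL13] A graph of maximum degree at most $d$, with $d\ge1$, has at most $(ed)^k$ connected $k$-vertex sets containing a given vertex.

## 2 Langevin dynamics with few random bits

**Definition 2.1.** Let $\beta\ge2$, $N\ge n\beta$, and $\tau>0$. Let $U:\mathbb R^n\to\mathbb R$ be smooth, let $\pi\propto e^{-U}$, and let $f:\mathbb R^n\to[0,1]$ be $\beta$-Lipschitz. Let $\mathcal Y=\{\ell\le0\}\subseteq[-N,N]^n$, where $\ell$ is the maximum of $M\le e^\beta$ affine functions $\ell_c$ with $\|\nabla\ell_c\|_1\le1$. We call $(U,f,\mathcal Y)$ *$(\beta,N,\tau)$-tame* if the following hold.

- **(T1)** Everywhere, $\nabla^2U\succeq\beta^{-1}I$ and $\|D^j\nabla U\|\le j!\,\beta^{j+1}$ for all $j\ge1$.
- **(T2)** $\pi(\ell>-4/\beta)\le\tau$.
- **(T3)** Let $y\in\mathcal Y$ and $F\in\{\partial_1U,\dots,\partial_nU,f\}$. There is a holomorphic function $F_y$ on the polydisc $\{v\in\mathbb C^n:\|v\|_\infty\le1/\beta\}$, bounded by $N$, such that $|F(y+v)-F_y(v)|\le\tau$ for all real $v$ in the polydisc.

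**Theorem 2.2** (Derandomized Langevin dynamics). *There is a universal constant $C_0$ with the following property. Suppose that $N\ge C_0$, that $(U,f,\mathcal Y)$ is $(\beta,N,N^{-C_0})$-tame, and that $\mathcal Y$ is given by rational inequalities. Then a deterministic algorithm estimates $\mathbb E_\pi f$ to within $1/N$.*

*The algorithm makes $\exp((\beta\log N)^{O(1)})$ evaluations of the $\partial_iU$ and $f$, all at points of $\mathcal Y$ and to accuracy $N^{-C_0}$. Its running time obeys the same bound, times a polynomial in the size of the description of $\mathcal Y$.*

### 2.1 The algorithm

**Choice of parameters.** Set
$$\tau=N^{-C_0},\qquad h=N^{-14},\qquad T=\lceil5\beta h^{-1}\log N\rceil,$$
and let $k$ be the least even integer with $2^{-k}\le\tau$. Set
$$\lambda=\beta\log\frac{(T+1)M}{\tau},\qquad r=\frac1{2\lambda},\qquad L=\Big\lceil\Big(\frac{256\beta^5k^2}{r}\Big)^2\Big\rceil,\qquad\delta=L^{-1/2}.$$
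Then $r\le1/\beta$ and $L=(\beta\log N)^{O(1)}$.

Since $C_0\le N$, each of $T,k,\lambda,L$ is at most $N^{O(1)}$ with an exponent independent of $C_0$. Every bound written $N^{O(1)}\tau$ below has this property, and $C_0$ is chosen last.

**The reference chain.** For $x_0\in\mathbb R^n$ and $\xi=(\xi_0,\dots,\xi_{T-1})\in\mathbb R^{nT}$, define $X_t=X_t(x_0,\xi)$ by $X_0=x_0$ and
$$X_{t+1}=X_t-h\nabla U(X_t)+\sqrt{2h}\,\xi_t.\tag{2.1}$$
By (T1), the map $y\mapsto y-h\nabla U(y)$ is $(1-h/\beta)$-Lipschitz. This chain is used only in the analysis.

**The generator.** Fix a prime $\mathsf p\in[\tau^{-2},2\tau^{-2}]$. Let $a_1,\dots,a_{nT}\in\{0,\dots,\mathsf p-1\}$ be the values, at distinct points, of a uniformly random polynomial of degree less than $2k^2$ over $\mathbb F_{\mathsf p}$. Let the $\omega_i$ be independent and uniform on $[0,1]$. With $\Phi$ the standard Gaussian distribution function, put
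$$\tilde\xi_i=\Phi^{-1}\Big(\frac{a_i+\omega_i}{\mathsf p}\Big),\qquad\hat\xi_i=\Phi^{-1}\Big(\frac{a_i+1/2}{\mathsf p}\Big).$$
The coordinates of $\tilde\xi$ are $2k^2$-wise independent standard Gaussians. Thus polynomials of degree at most $2k^2$ have the same expectation at $\tilde\xi$ as at a standard Gaussian vector. Also,
$$\mathbb E|\tilde\xi_i-\hat\xi_i|=O(\sqrt{\log\mathsf p}/\mathsf p)=O(\tau).$$

Take $L$ independent copies, and set $\tilde H=\delta\sum_j\tilde\xi^{(j)}$ and $\hat H=\delta\sum_j\hat\xi^{(j)}$. The vector $\hat H$ is determined by a seed of $O(Lk^2\log\mathsf p)=(\beta\log N)^{O(1)}$ bits.

**The algorithm.** Fix $Y_0\in\mathcal Y$. For each seed, compute
$$Y_{t+1}=\mathrm{Proj}_{\mathcal Y}\big(Y_t-h\nabla U(Y_t)+\sqrt{2h}\,\hat H_t\big),\qquad 0\le t<T,$$
and output the average of $f(Y_T)$ over all seeds.

The argument of each projection is computed to accuracy $O(\tau)$ per coordinate and rounded to $O(\log(1/\tau))$ bits. The projection itself is a rational convex quadratic program, solvable exactly in polynomial time [KTK79]. The complexity is therefore as stated in Theorem 2.2.

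### 2.2 The trajectory is close to a low-degree polynomial

**Lemma 2.3.** *For all $x_0$, $\xi$, $t\le T$, and $j\ge1$, we have $\|D_\xi^jX_t\|\le j!\,(8\beta^5)^j$.*

*Proof.* Let $\gamma_j$ be the supremum of $\|D^j_\xi X_t\|$. Write $J_t=D_\xi X_t$ and $A_t=I-h\nabla^2U(X_t)$. Since $X_t$ does not depend on $\xi_t$,
$$J_{t+1}J_{t+1}^{\mathsf T}=A_tJ_tJ_t^{\mathsf T}A_t+2hI.$$
As $\|A_t\|\le1-h/\beta$, this gives $\gamma_1^2\le2\beta$, and so $\gamma_1\le\beta$.

For $j\ge2$, the Faà di Bruno formula gives
$$D^jX_{t+1}=A_tD^jX_t-h\sum_{\mathcal P}D^{|\mathcal P|}\nabla U(X_t)\circ\bigotimes_{B\in\mathcal P}D^{|B|}X_t,$$
where $\mathcal P$ ranges over the partitions of $[j]$ into at least two blocks. Operator norms multiply under tensor products. Summing the geometric series in $t$ and using (T1),
$$\gamma_j\le\beta\sum_{\mathcal P}|\mathcal P|!\,\beta^{|\mathcal P|+1}\prod_{B\in\mathcal P}\gamma_{|B|}.$$
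In terms of $c_j=\beta\gamma_j/j!$, we have $c_1\le\beta^2$ and
$$c_j\le\beta^3\sum_{l\ge2}\ \sum_{j_1+\dots+j_l=j}c_{j_1}\cdots c_{j_l},$$
where all $j_i\ge1$.

Let $s=1/(8\beta^5)$ and $E_m=\sum_{j\le m}c_js^j$, with $E_0=0$. If $E_m\le1/(4\beta^3)$, then
$$E_{m+1}\le\beta^2s+\frac{\beta^3E_m^2}{1-E_m}\le\frac1{8\beta^3}+\frac1{8\beta^3}.$$
By induction, $E_m\le1/(4\beta^3)$ for every $m$. In particular $c_js^j\le1$, which proves the claim. ∎

Fix a *base* $(x_0,z)\in\mathbb R^n\times\mathbb R^{nT}$, and regard $X_t=X_t(x_0,z+\delta\xi)$ as a function of a standard Gaussian $\xi$. Let $\bar X_t=\mathbb EX_t$. Let $Q_t(\xi)$ be the coordinatewise orthogonal projection of $X_t$, in Gaussian $L^2$, onto polynomials of degree less than $k$.

**Lemma 2.4.** *For every base, every $t\le T$, and every coordinate $i$,*
$$\|X_{t,i}-Q_{t,i}\|_{L^{2k}}\le\tau,\qquad\|X_{t,i}-\bar X_{t,i}\|_{L^{2k}}\le r/8,\qquad\|Q_{t,i}-\bar X_{t,i}\|_{L^{2k}}\le r/4.$$

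*Proof.* Write $u=X_{t,i}$ and $q=Q_{t,i}$. By Lemma 2.3, $\|D^ju\|_{\rm HS}\le j!\,(8\beta^5\delta)^j$.

Gaussian integration by parts gives $\mathbb ED^j(u-q)=0$ for $j<k$, and $D^kq=0$. Applying (F2) $k$ times,
$$\|u-q\|_{L^{2k}}\le(2\sqrt{2k})^k\,k!\,(8\beta^5\delta)^k\le(16\beta^5\delta k\sqrt{2k})^k\le(r/8)^k\le\min\{\tau,r/8\}.$$
One application of (F2) gives the second bound. The third follows from the triangle inequality. ∎

### 2.3 Replacing one block

Local analyticity gives a polynomial approximation whose error is itself bounded by a polynomial.

**Lemma 2.5.** *Let $m\le N^{O(1)}$, and let $G:\mathbb R^m\to\mathbb R$ be $N^{O(1)}$-Lipschitz. Suppose that for real $v$ with $\|v\|_\infty\le r$, the value $G(y+v)$ is within $\tau$ of a holomorphic function bounded by $N$ on the polydisc of radius $r$. Then there are a real polynomial $P$ of degree less than $k$ and a number $B=N^{O(1)}$ such that, for all $v\in\mathbb R^m$,*
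$$|G(y+v)-P(v)|\le W(v):=B\Big(\tau+\sum_{i=1}^m(2v_i/r)^k\Big).$$

*Proof.* Let $P$ be the real part of the Taylor polynomial of degree $k-1$ of the holomorphic function, and put $\theta=\|v\|_\infty/r$. By Cauchy's estimate along the line through $v$, the homogeneous part of degree $j$ is at most $N\theta^j$ in modulus.

If $\theta\le1/2$, the error is at most $\tau+2N2^{-k}\le3N\tau$. If $\theta>1/2$, then $|P(v)|\le Nk(2\theta)^k$, and the Lipschitz bound gives $|G(y+v)|\le N^{O(1)}(2\theta)^k$. Finally, $(2\theta)^k\le\sum_i(2v_i/r)^k$ because $k$ is even. ∎

**Detecting atypical trajectories.** For a sequence $\mathbf x=(x_0,\dots,x_T)$, define
$$\Gamma(\mathbf x)=\sum_{t,c}\exp\big(\lambda(\ell_c(x_t)+2/\beta)\big),\qquad\Psi=\frac{\Gamma}{1+\Gamma}.$$
By the choice of $\lambda$,
$$\max_t\ell(x_t)\le-3/\beta\ \Rightarrow\ \Psi\le\tau,\qquad\qquad\max_t\ell(x_t)\ge-1/\beta\ \Rightarrow\ \Psi\ge1-\tau.\tag{2.2}$$

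The function $\Psi$ is $\lambda$-Lipschitz. A complex perturbation of sup norm at most $r$ multiplies each term of $\Gamma$ by $e^\zeta$ with $|\zeta|\le1/2$. Hence $\mathrm{Re}\,\Gamma>0$ and $|\Psi|\le1$ on this polydisc, and Lemma 2.5 applies to $\Psi$ at every real point.

Call a base *regular* if $\bar X_t\in\mathcal Y$ for all $t\le T$. Write $\mathbb E$ and $\tilde{\mathbb E}$ for expectations when the free block is a standard Gaussian $\xi$ and when it is $\tilde\xi$, respectively. Write $\mathbf X=(X_0,\dots,X_T)$.

**Lemma 2.6.** *There is $\epsilon_1=N^{O(1)}\tau$ such that the following hold.*

1. *For a regular base, $|\tilde{\mathbb E}f(X_T)-\mathbb Ef(X_T)|\le\epsilon_1$ and $|\tilde{\mathbb E}\Psi(\mathbf X)-\mathbb E\Psi(\mathbf X)|\le\epsilon_1$.*
2. *For any other base, $\mathbb E\Psi(\mathbf X)\ge1-\epsilon_1$.*

*Proof.* For part 2, suppose $\ell(\bar X_t)>0$. By Lemma 2.4 and Markov's inequality, $\|X_t-\bar X_t\|_\infty\le r\le1/\beta$ with probability at least $1-n\tau$. On this event $\ell(X_t)\ge-1/\beta$, and (2.2) gives the claim.

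For part 1, let $\|\cdot\|$ and $\|\cdot\|_\sim$ be the $L^2$ norms under $\xi$ and $\tilde\xi$. By (T3), Lemma 2.5 applies to $\partial_iU$ and $f$ at each $\bar X_t$. It also applies to $\Psi$ at $(\bar X_0,\dots,\bar X_T)$.

Let $G$ be one of these functions, let $\bar X$ be the corresponding center, and let $Q$ be the corresponding vector of polynomials. Both $P(Q-\bar X)$ and $W(Q-\bar X)$ have degree at most $k^2$. By Lemma 2.4, $\|(2(Q_i-\bar X_i)/r)^k\|\le2^{-k}$ for each coordinate, so
$$\|W(Q-\bar X)\|_\sim=\|W(Q-\bar X)\|\le N^{O(1)}\tau.$$
Replace $G(Q)$ by $P(Q-\bar X)$, match moments, and replace it back. For any polynomial $A$ of degree less than $k$, this gives
$$\|G(Q)-A\|_\sim\le\|G(Q)-A\|+N^{O(1)}\tau,\qquad|\tilde{\mathbb E}G(Q)-\mathbb EG(Q)|\le N^{O(1)}\tau.\tag{2.3}$$

Now consider the residual of the polynomials in the recursion (2.1):
$$\rho_t(\xi)=Q_{t+1}-Q_t+h\nabla U(Q_t)-\sqrt{2h}\,(z_t+\delta\xi_t).$$
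The true trajectory has zero residual, and the gradient step is nonexpansive. Therefore
$$\|\rho_t\|\le\|Q_{t+1}-X_{t+1}\|+\|Q_t-X_t\|\le2\sqrt n\,\tau.$$
Each coordinate of $\rho_t$ has the form $h(G(Q)-A)$. Thus (2.3) yields $\|\rho_t\|_\sim\le N^{O(1)}\tau$.

For every value of the noise, nonexpansiveness and $Q_0=x_0$ give $|X_t-Q_t|\le\sum_{s<t}|\rho_s|$. Consequently $\|X_t-Q_t\|_\sim\le N^{O(1)}\tau$.

Since $f$ and $\Psi$ are Lipschitz, we may replace $X$ by $Q$ under either noise distribution at a cost of $N^{O(1)}\tau$. The second inequality in (2.3) completes the proof. ∎

### 2.4 Proof of Theorem 2.2

Throughout, the reference chain starts from $X_0\sim\pi$, independent of the noise.

**Gaussian noise.** Let $\mathrm dZ_s=-\nabla U(Z_s)\,\mathrm ds+\sqrt2\,\mathrm dB_s$ with $Z_0=X_0$, so that $Z_s\sim\pi$ for all $s$. Drive (2.1) by the normalized increments of the same Brownian motion. Nonexpansiveness and $\nabla^2U\preceq\beta^2I$ give
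$$|X_t-Z_{th}|\le\beta^2\int_0^{Th}|Z_s-Z_{h\lfloor s/h\rfloor}|\,\mathrm ds.$$
Integrating the inequality $e^{-U(y-u)}\ge e^{-U(y)+u\cdot\nabla U(y)-\beta^2|u|^2/2}$ over $y$ shows that $\mathbb E_\pi e^{u\cdot\nabla U}\le e^{\beta^2|u|^2/2}$. Hence $\|\nabla U\|_{L^p(\pi)}=O(\beta\sqrt{np})$ for $p\ge2$, and the integrand above has $L^p$ norm $O(\sqrt{hnp})$. For $C_0$ large enough, it follows that
$$\|X_t-Z_{th}\|_{L^p}\le O(\beta^2Th\sqrt{hnp})\le N^{-3}\sqrt p.$$

Taking $p=2$ gives $|\mathbb Ef(X_T)-\mathbb E_\pi f|\le2N^{-2}$. Taking $p=C_0$ gives $\mathbb P(|X_t-Z_{th}|>1/\beta)\le\tau$. Together with (T2) and (2.2), this implies $\mathbb E\Psi(\mathbf X)\le N^{O(1)}\tau$.

**Hybrid argument.** For $0\le j\le L$, drive the chain by
$$\delta\big(\tilde\xi^{(1)}+\dots+\tilde\xi^{(j)}+\xi^{(j+1)}+\dots+\xi^{(L)}\big),$$
where the $\xi^{(i)}$ are independent standard Gaussian vectors. Let $\psi_j$ and $\varphi_j$ be the resulting expectations of $\Psi(\mathbf X)$ and $f(X_T)$. The case $j=0$ is standard Gaussian noise, and the case $j=L$ is $\tilde H$.

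To compare $j-1$ with $j$, condition on $X_0$ and on all blocks except the $j$-th. This specifies a base. Since $\Psi\le1$, both parts of Lemma 2.6 imply $\tilde{\mathbb E}\Psi\le\mathbb E\Psi+\epsilon_1$. Thus
$$\psi_j\le\psi_{j-1}+\epsilon_1,\qquad\text{and so}\qquad\max_j\psi_j\le N^{O(1)}\tau.$$
By part 2 of the lemma, the base fails to be regular with probability at most $2\psi_{j-1}$. Therefore $|\varphi_j-\varphi_{j-1}|\le\epsilon_1+2\psi_{j-1}$. Summing over $j$ gives $|\varphi_L-\varphi_0|\le N^{O(1)}\tau$.

**The projected chain.** Drive $X$ by $\tilde H$ and $Y$ by $\hat H$. By (2.2), all $X_t$ lie in $\mathcal Y$ except with probability at most $2\psi_L$. When they do, projection onto $\mathcal Y$ fixes each $X_t$ and is nonexpansive. Hence
$$|Y_T-X_T|\le(1-h/\beta)^T\cdot2N\sqrt n+N^{O(1)}\tau+\sqrt{2h}\sum_t|\hat H_t-\tilde H_t|.$$
The first term is at most $2\sqrt n\,N^{-4}$, and the last has expectation at most $N^{O(1)}\tau$.

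The output of the algorithm is therefore within $O(N^{-2})+N^{O(1)}\tau$ of $\mathbb E_\pi f$. This is at most $1/N$ when $C_0$ is a sufficiently large universal constant. ∎

## 3 Volume of sparse packing bodies

We reduce volume computation to estimating the probability of one additional constraint, and then verify (T1)–(T3) for that problem.

Let $\mathcal K$ be a $\Delta$-sparse packing body. Let $g_*$ be one more packing gauge, on a set $S_*$ of size at most $\Delta$. Replacing each gauge $g$ by $\max\{g,\|\cdot\|_\infty\}$ does not change the constraints inside the cube, so we assume $g\ge\|\cdot\|_\infty$.

**Choice of parameters.** For a sufficiently large universal constant $C_1$, put $R=\lceil C_1\Delta\log(n\Delta/\varepsilon)\rceil$ and
$$\eta=R^{-10},\quad\zeta=R^{-16},\quad\sigma=R^{-19},\quad\beta=R^{50},\quad N=e^R,\quad\tau=e^{-R^2},\quad k_0=2R^2.$$
Then $N\ge\max\{n\beta,C_0\}$ and $\tau\le N^{-C_0}$.

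### 3.1 Change of variables and smoothing

For $w\in\mathbb R^n$, define
$$\|w\|_S=g_S\big((w_i^2)_{i\in S}\big)^{1/2}.$$
This is a norm in the coordinates of $S$. Indeed, the triangle inequality follows from $(a+b)^2\le a^2/t+b^2/(1-t)$ after optimizing over $t\in(0,1)$. The norm is nondecreasing in each $|w_i|$, and $\|w\|_S\le|w_S|$.

If $x$ is uniform on $\mathcal K$, then $w=(\sqrt{x_i})_i$ has law
$$\mu(\mathrm dw)\propto\prod_iw_i\,\mathbf 1[0\le w_i\le1]\ \prod_{S\in\mathcal S}\mathbf 1[\|w\|_S\le1]\ \mathrm dw.$$
The support is convex, and $-\log w_i$ has second derivative at least $1$ on $(0,1]$. Thus $\mu$ is $1$-strongly logconcave.

Let $\pi=e^{-U}$ be the density of $w+\sigma G$, where $w\sim\mu$ and $G$ is an independent standard Gaussian vector. The conditional law of $w$ given $w+\sigma G=y$ is
$$\mu_y(\mathrm dw)\propto e^{-|w-y|^2/2\sigma^2}\mu(\mathrm dw).$$
Write $m(y)$ for its mean, and set $f(y)=\mu_y(\|w\|_{S_*}\le1)$, with this norm defined by $g_*$. Then
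$$\nabla U(y)=\frac{y-m(y)}{\sigma^2},\qquad\mathbb E_\pi f=\frac{\mathrm{vol}(\mathcal K\cap\{g_*\le1\})}{\mathrm{vol}\,\mathcal K}.\tag{3.1}$$

The next proof uses Appell polynomials, which also appear in recent work on the KLS conjecture [BK26]. Only an elementary bound is needed here.

**Lemma 3.1.** *We have $\nabla^2U\succeq\frac12I$ and $\|D^j\nabla U\|\le j!\,\sigma^{-j-1}$ for all $j\ge1$. Moreover, $f$ is $\sigma^{-1}$-Lipschitz.*

*Proof.* By (F1), $\mu_y$ has Poincaré constant at most $\sigma^2/(1+\sigma^2)$. Since $\nabla^2U=\sigma^{-2}I-\sigma^{-4}\mathrm{cov}\,\mu_y$,
$$(1+\sigma^2)^{-1}I\preceq\nabla^2U\preceq\sigma^{-2}I.$$
Also, $\nabla f=\sigma^{-2}\mathrm{cov}_{\mu_y}(\mathbf 1[\|w\|_{S_*}\le1],w)$ has length at most $\sigma^{-1}$.

For higher derivatives, define symmetric tensors $A_j(w)$ by the expansion, near $\theta=0$,
$$\frac{e^{\theta\cdot w}}{\mathbb E_{\mu_y}e^{\theta\cdot w}}=\sum_{j\ge0}\frac{\langle A_j(w),\theta^{\otimes j}\rangle}{j!}.$$
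Then $A_0=1$ and $\mathbb E_{\mu_y}A_j=0$ for $j\ge1$. For a symmetric $j$-tensor $B$ with slices $B_i$, we have $\partial_i\langle A_j,B\rangle=j\langle A_{j-1},B_i\rangle$. The Poincaré inequality and induction give
$$\mathbb E_{\mu_y}\langle A_j,B\rangle^2\le\sigma^{2j}(j!)^2\|B\|_{\rm HS}^2.$$

The measure $\mu_{y+v}$ is the tilt of $\mu_y$ by $\theta=v/\sigma^2$. Hence, for a unit vector $u$ and $j\ge1$,
$$D^j\langle u,m\rangle(y)=\sigma^{-2j}\,\mathbb E_{\mu_y}[\langle u,w-m(y)\rangle A_j(w)].$$
By Cauchy–Schwarz, its Hilbert–Schmidt norm is at most $j!\,\sigma^{1-j}$. Equation (3.1) now gives the claim for $j\ge2$. ∎

### 3.2 A typical polytope

Constraints on disjoint sets of variables are unlikely to be nearly tight at the same time.

**Lemma 3.2.** *If $\mathcal T\subseteq\mathcal S$ consists of pairwise disjoint sets and $t\in(0,1)$, then*
$$\mu\big(\|w\|_S>1-t\ \text{ for all }S\in\mathcal T\big)\le(2\Delta t)^{|\mathcal T|}.$$

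*Proof.* We work in the original coordinates. Draw each $x_S$, for $S\in\mathcal T$, uniformly from $\{g_S\le1\}$. Draw the remaining coordinates uniformly from $[0,1]$, all independently. Conditioning on $x\in\mathcal K$ gives the uniform distribution on $\mathcal K$.

Before conditioning, the radii $r_S=g_S(x_S)$ are independent with $\mathbb P(r_S\le s)=s^{|S|}$. They are also independent of the directions $x_S/r_S$ and of the remaining coordinates.

Fix the directions and the remaining coordinates. The event $x\in\mathcal K$ is then decreasing in the radii, while the event that every $r_S>(1-t)^2$ is increasing. By (F3), conditioning on the former cannot raise the probability of the latter. That probability is $\prod_S(1-(1-t)^{2|S|})\le(2\Delta t)^{|\mathcal T|}$. ∎

**Spread trees.** Join two constraints when they share a variable. Closed neighborhoods in this graph have size at most $\Delta^2$. A *spread tree* is a set of $k_0$ pairwise disjoint constraints that becomes connected when constraints at distance two are joined. By (F4), there are at most $n\Delta(e\Delta^4)^{k_0}$ spread trees.

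Every connected set of at least $k_0\Delta^2$ constraints contains a spread tree. To see this, start with any one constraint in the set. While fewer than $k_0$ have been chosen, their closed neighborhoods do not cover the set. By connectivity, some member is then at distance exactly two from the chosen constraints, and we add it.

**Linearizing the norms.** For each $S$, we compute a function $p_S$ such that
$$\big|p_S(y)-\|y\|_S\big|\le\zeta/4\qquad\text{for }y_S\in[-1,2]^S.$$
It is a maximum of $R^{O(\Delta)}$ rational affine functions with slopes in $[-1,1]^S$.

To construct it, take grids of mesh $c\zeta/\Delta$ in $[-1,2]^S$ and $[-1,1]^S$, for a small constant $c$. With $y'$ and $a$ ranging over the respective grids, set
$$p_S(y)=\max_a\Big(a\cdot y_S-\max_{y'}\big(a\cdot y'-\|y'\|_S\big)\Big),$$
using sufficiently accurate rational values of the norm. At a grid point, this is at most the norm. Choosing $a$ nearest to a subgradient gives the reverse inequality up to $O(c\zeta)$. The Lipschitz property extends both bounds to the whole cube.

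Define $\mathcal Y$ to be the set of $y$ satisfying

- **(a)** $-\zeta\le y_i\le1+\zeta$ for every $i$;
- **(b)** $p_S(y)\le1+\zeta$ for every $S\in\mathcal S$;
- **(c)** $k_0^{-1}\sum_{S\in\mathcal T}p_S(y)\le1-\eta$ for every spread tree $\mathcal T$.

Expanding the maxima and dividing by $\Delta$ gives affine inequalities $\ell_c\le0$ with $\|\nabla\ell_c\|_1\le1$. Their number is $\exp(O(R^4))\le e^\beta$, and they can be listed in time $\exp(R^{O(1)})$.

**Lemma 3.3.** *The polytope $\mathcal Y$ satisfies (T2).*

*Proof.* Write $y=w+\sigma G$. Suppose that the average of $\|w\|_S$ over a spread tree exceeds $1-2\eta$. Since $\|w\|_S\le1$, at least half of its constraints have $\|w\|_S>1-4\eta$. By Lemma 3.2, the probability that this happens for some spread tree is at most
$$n\Delta(e\Delta^4)^{k_0}\,2^{k_0}(8\Delta\eta)^{k_0/2}\le n\Delta e^{-k_0}\le\tau/2.$$
Also, $\|\sigma G\|_\infty\le\zeta/(4\Delta)$ except with probability $2ne^{-R^4/2}\le\tau/2$.

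Outside these events, (a)–(c) all hold with slack at least $\zeta/2$. Hence $\ell(y)\le-\zeta/(2\Delta)\le-4/\beta$. ∎

### 3.3 The conditional distribution nearly factorizes

**Lemma 3.4.** *The triple $(U,f,\mathcal Y)$ satisfies (T3). At any rational $y\in\mathcal Y$, the functions $\partial_iU$ and $f$ can be evaluated to accuracy $\tau$ in time $\exp(R^{O(1)})$ times a polynomial in the bit length of $y$.*

*Proof.* Fix $y\in\mathcal Y$. Call $S$ *near* if $p_S(y)>1-\eta$, and *far* otherwise. By (c), no spread tree consists entirely of near constraints. Thus each connected component of near constraints has fewer than $k_0\Delta^2$ members, and involves at most $k_0\Delta^3\le R^5$ variables.

Partition the variables into the blocks given by these components, with singleton blocks for all remaining variables. For real $v$ with $\|v\|_\infty\le1/\beta$, put $y'=y+v$. Let $\nu_{y'}$ be the measure obtained from $\mu_{y'}$ by dropping the far constraints and renormalizing. It is a product measure over the blocks.

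**(1) The far constraints are negligible.** We have $y'\in[-2\zeta,1+2\zeta]^n$ and $\|y'\|_S\le1+2\zeta$ for all $S$. Let $y^+$ be the coordinatewise projection of $y'$ onto $[0,1]^n$, so that $\|y^+\|_S\le\|y'\|_S$. For a block $I$, consider the box
$$(1-4\Delta\zeta)\,y_I^++[\zeta,2\zeta]^I.$$
It lies in $[\zeta,1]^I$. It satisfies the near constraints of the block, because $(1-4\Delta\zeta)(1+2\zeta)+2\Delta\zeta\le1$. All its points are within $R\zeta$ of $y'_I$ in sup norm.

The unnormalized density of the block is $\prod_{i\in I}w_i\,e^{-|w_I-y'_I|^2/2\sigma^2}$ on its feasible set. Integrating over the box shows that the normalizing constant is at least
$$\zeta^{2|I|}\exp\Big(-\frac{|I|R^2\zeta^2}{2\sigma^2}\Big)\ge e^{-R^{13}}.\tag{3.2}$$
The points with $\|w_I-y'_I\|_\infty>R^{-11}$ contribute at most $e^{-R^{16}/2}$ to this constant. Therefore
$$\nu_{y'}\big(\|w-y'\|_\infty>R^{-11}\big)\le ne^{-R^{15}}.$$

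If $\|w-y'\|_\infty\le R^{-11}$, every far constraint holds, since
$$\|w\|_S\le1-\eta+\zeta+\sqrt\Delta\,R^{-11}\le1.$$
The measure $\mu_{y'}$ is $\nu_{y'}$ conditioned on the far constraints, so their total variation distance is at most $ne^{-R^{15}}$. By (3.1), replacing $\mu_{y'}$ by $\nu_{y'}$ changes $f(y')$ and each $\partial_iU(y')$ by at most $\tau/2$.

**(2) Analyticity.** Let $\phi$ be either $w_i$ or $\mathbf 1[\|w\|_{S_*}\le1]$. It takes values in $[0,1]$ and depends on a union $I$ of at most $\Delta$ blocks, so $|I|\le R^6$. Since $\nu$ is a product measure,
$$\mathbb E_{\nu_{y+v}}\phi=\frac{\mathbb E_{\nu_y}[\phi\,e^{v_I\cdot w_I/\sigma^2}]}{\mathbb E_{\nu_y}[e^{v_I\cdot w_I/\sigma^2}]}.$$
For complex $v$ with $\|v\|_\infty\le1/\beta$, the exponent has modulus at most $R^{6+38-50}\le1/2$. The denominator then has modulus at least $2-\sqrt e$, and the numerator has modulus at most $\sqrt e$.

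The ratio is therefore holomorphic and bounded by $5$. Substituting it into the definition of $f$ and into (3.1) gives functions $F_y$ bounded by $8\sigma^{-2}\le N$. This proves (T3).

**(3) Evaluation.** It remains to compute $\mathbb E_{\nu_y}\phi$. This is a ratio of two integrals over $[0,1]^I$, with denominator at least $e^{-R^{14}}$ by (3.2).

Each integrand is an $R^{O(1)}$-Lipschitz function bounded by $1$, multiplied by $R^{O(1)}$ indicators of the form $\mathbf 1[\|w\|_S\le1]$. By homogeneity, the set where $\big|\|w\|_S-1\big|\le t$ has volume $O(\Delta t)$ for $t\le1/\Delta$.

Thus a grid of mesh at most $e^{-R^{15}}$, with evaluations to the same accuracy, determines $f(y)$ and $\partial_iU(y)$ to within a further $\tau/2$. Such a grid can be chosen with $\exp(O(R^{21}))$ points. ∎

### 3.4 Computing the volume

*Proof of Theorem 1.1.* List the constraints as $S_1,\dots,S_q$, where $q\le n\Delta$. Let $\mathcal K_j$ be the unit cube intersected with the first $j$ constraints. Each $\mathcal K_j$ is a $\Delta$-sparse packing body, and
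$$\mathrm{vol}\,\mathcal K=\prod_{j=1}^q\frac{\mathrm{vol}\,\mathcal K_j}{\mathrm{vol}\,\mathcal K_{j-1}}.$$
Dividing the coordinates in $S_j$ by $\Delta$ maps $\mathcal K_{j-1}$ into $\mathcal K_j$. Hence each ratio is at least $\Delta^{-\Delta}$.

Apply the construction above to $\mathcal K_{j-1}$ with $g_*=g_{S_j}$. By Lemmas 3.1, 3.3, and 3.4, the resulting triple is $(\beta,N,\tau)$-tame. Theorem 2.2 and (3.1) then give the $j$-th ratio to additive error
$$e^{-R}\le\frac{\varepsilon\,\Delta^{-\Delta}}{4n\Delta}$$
in time $\exp(R^{O(1)})$. The product of these estimates has relative error at most $\varepsilon$. ∎

*Proof of Corollary 1.2.* For part 1, rescale each variable so that the largest entry of its column of $A$ is $1$. This changes the volume by a known factor, and the rows become packing gauges.

For part 2, Stanley [Sta86] showed that the number of linear extensions is $n!$ times the volume of the chain polytope
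$$\Big\{x\ge0:\ \sum_{v\in C}x_v\le1\ \text{ for every chain }C\Big\}.$$
For each element $v$, let $S_v$ consist of $v$ and the elements comparable to it. Let $g_{S_v}(x)$ be the largest weight of a chain through $v$, which is computable by dynamic programming. These gauges present the chain polytope as a $(\Delta+1)$-sparse packing body. ∎

## 4 Dense interactions

We use the Gaussian decomposition from [BB19].

*Proof of Theorem 1.3.* Adding a multiple of the identity to $J$ changes the partition function by a known factor. We may therefore assume that $\frac\kappa3I\preceq J\preceq(1-\frac\kappa3)I$.

Let $s$ follow the Ising distribution, and let $y=Js+J^{1/2}G$ for an independent standard Gaussian $G$. The joint density is proportional to $\exp((y+b)\cdot s-\frac12y^{\mathsf T}J^{-1}y)$. Thus $y$ has law $\pi\propto e^{-U}$, where
$$U(y)=\tfrac12y^{\mathsf T}J^{-1}y-\sum_i\log\cosh(y_i+b_i).$$
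For $f(y)=\frac12(1+\tanh(y_1+b_1))$, we have $\mathbb E_\pi f=\mathbb P(s_1=1)$.

Take $\beta=\lceil C(\kappa^{-1}+\log n)\rceil$, $N=\lceil n/(\kappa\varepsilon)\rceil^{2C}$, and $\mathcal Y=[-\sqrt N,\sqrt N]^n$, for a large integer constant $C$. We verify tameness.

- **(T1).** The Hessian of $U$ lies between $\frac\kappa3I$ and $\frac3\kappa I$. For $j\ge2$, the tensor $D^j\nabla U$ is diagonal. Its norm is at most $2\,j!$ by Cauchy's estimate, because $|\tanh z|\le2$ when $|\mathrm{Im}\,z|\le1$.
- **(T2).** Each $y_i$ is the sum of a term of magnitude at most $\sqrt n$ and a centered Gaussian of variance at most $1$. So $\pi(\ell>-4/\beta)\le2ne^{-N/8}\le N^{-C_0}$.
- **(T3).** The functions $\partial_iU$ and $f$ are themselves holomorphic on the required polydiscs. They are bounded there by $3\kappa^{-1}\sqrt n(\sqrt N+1)+2\le N$.

Theorem 2.2 therefore estimates $\mathbb P(s_1=1)$ to within $1/N$. Fix $s_1$ to the value with the larger estimate, which has true probability at least $1/3$. The remaining spins form an Ising model whose interaction matrix is a principal submatrix of $J$, so the same spectral bounds hold.

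Repeating this for all spins gives a configuration $s^*$, together with its probability to relative error $O(n/N)$. The partition function is the weight of $s^*$ divided by this probability. ∎
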